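\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
{\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\scalW}{{\rm scal}^{\rm W}}
\newcommand{\ii}{{\rm i}}
\newcommand{\eps}{\varepsilon}

\title{Kohn--Dirac Operators, Index Theory, and Topological\\ Obstructions to Positive Webster Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

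\begin{document}
\maketitle

\begin{abstract}
We show that positive Webster scalar curvature restricts the topology of a closed, strictly pseudoconvex CR manifold $M^{2m+1}$, $m\geq 2$, with no assumption on the torsion. If $M$ is spin and $m$ is even, it forces the Rosenberg index to vanish. For every $m\geq 2$ it is impossible on aspherical manifolds whose fundamental group embeds coarsely into Hilbert space. If $M$ is spin and $4$ divides $m$, the dimension of the Kohn--Rossi group $H^{\frac m2}(M,\sqrt{\cK})$ is congruent modulo $2$ to the $\alpha$-invariant. The proofs rest on an elliptic deformation of the Kohn--Dirac operator, which is invertible once the Kohn Laplacian has a spectral gap in a single non-extremal degree.

\medskip\noindent
{\em 2020 Mathematics Subject Classification:} 32V05; 53C27; 58J20; 32L20
\end{abstract}

\section{Introduction}\label{Sec1}

On a closed Riemannian spin manifold the identity
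\[
D^2=\nabla^*\nabla+\frac{{\rm scal}}{4}
\]
is used in two steps. First, positive scalar curvature makes the Dirac operator $D$ invertible. Second, an {\em index} of $D$ is the same for all metrics, so a non-zero index rules out positive scalar curvature on the manifold altogether. In this way the $\hat A$-genus \cite{Lich}, the $\alpha$-invariant \cite{Hitch}, enlargeability \cite{GL1} and the Rosenberg index \cite{Ros} become obstructions.

On a closed, strictly pseudoconvex CR manifold $M^{2m+1}$ the first step is available. Kohn's harmonic theory \cite{FK} represents Kohn--Rossi cohomology classes by harmonic forms, Tanaka \cite{Tan} found Weitzenb\"ock formulas for them, and Petit \cite{Pet} gave a spinorial treatment. Building on this, Leitner \cite[Theorem~10.3 and Corollary~10.4]{Lei} proved vanishing theorems for twisted Kohn--Rossi groups. In particular, if $M$ is spin and $m$ is even, positive Webster scalar curvature $\scalW$ implies
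\begin{equation}\label{leitner}
H^{\frac m2}\big(M,\sqrt{\cK}\big)=\{0\},
\end{equation}
where $\cK$ is the canonical bundle. Later work on the Kohn--Dirac operator concerns eigenvalue estimates \cite{HL} and mass formulas \cite{CC,CCK}. Further vanishing theorems use spherical structures \cite{Tak} or the full curvature operator \cite{Tao}.

The obstruction \eqref{leitner} refers to one given CR structure, and the existence of positive Webster scalar curvature does depend on the CR structure \cite{ST}. The second step is not immediate, since the Kohn--Dirac operator $D_\theta$ is not elliptic and its kernel is in general infinite dimensional. If the Webster torsion vanishes, one can shrink the characteristic direction and obtain a Riemannian metric of positive scalar curvature. With torsion this fails: the $3$-torus carries positive Webster scalar curvature. We are not aware of an earlier example of a closed manifold which has strictly pseudoconvex CR structures, but none with $\scalW>0$.

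In this paper we carry out the second step for $m\geq 2$. If some adapted pseudo-Hermitian form on $M$ has $\scalW>0$, we prove the following.
\begin{enumerate}\itemsep=0pt
\item[(1)] If $M$ is spin and $m$ is even, the Rosenberg index of $M$ in $KO_{2m+1}(C^*\pi_1(M))$ vanishes. In particular, $M$ is not enlargeable (Theorem~\ref{Rosenberg}).
\item[(2)] If $\pi_1(M)$ embeds coarsely into Hilbert space, $M$ is not aspherical (Theorem~\ref{aspherical}).
\item[(3)] If $M$ is simply connected, it admits a Riemannian metric of positive scalar curvature (Corollary~\ref{simply}).
\end{enumerate}
Behind (3) is an index formula for the group in \eqref{leitner}, which needs no curvature assumption. If $M$ is spin and $4$ divides $m$, then
\[
\dim H^{\frac m2}\big(M,\sqrt{\cK}\big)\equiv\alpha(M)\quad\operatorname{mod}2
\]
(Theorem~\ref{parity}). On the way to (2) we extend \eqref{leitner} to every degree $0<q<m$, with coefficients in $\cK^{(m-q)/m}$, and we show that no other exponent between $0$ and $1$ works.

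For example, no strictly pseudoconvex CR structure on a Heisenberg nilmanifold of dimension at least $5$ has positive Webster scalar curvature. This is a CR counterpart of the Geroch conjecture for tori. The same holds for certain simply connected circle bundles over hyperK\"ahler manifolds, where \cite{Lei} treats the natural CR structure. In both cases the supremum of the CR Yamabe constants over all CR structures is zero.

The method is to add two terms to $D_\theta$: a small multiple of the derivative in characteristic direction, and a potential which changes sign at the degree $q$. The result is a Riemannian Dirac operator up to a term of order zero, and we estimate it from below directly. A link between the $\bar\partial_b$-complex and the ${\rm spin}^\CC$ Dirac operator is suggested by the index theory of Toeplitz operators \cite{BdM,BDT}. The limit we take is the sub-Riemannian limit, studied for differential forms in \cite{Rum}. Deformed Dirac operators in an adiabatic limit were used for leafwise positive scalar curvature in \cite{Zha}. Our proofs do not rely on these works. They require a root of $\cK$, on a covering, whose order divides $m$, and so they leave open whether (1) holds for odd $m\geq 3$.

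Sections~\ref{Sec2} and~\ref{Sec3} fix notation. Section~\ref{Sec4} contains the vanishing theorem. In Section~\ref{Sec5} we deform the Kohn--Dirac operator and prove the main estimate (Theorem~\ref{main}). The formula for the $\alpha$-invariant follows in Section~\ref{Sec6}, and the obstructions involving the fundamental group in Section~\ref{Sec7}. Section~\ref{Sec8} gives examples.

\section{Pseudo-Hermitian geometry}\label{Sec2}

We use the conventions of \cite{Lei}; for the facts in this section see \cite{Lee,Tan,Web}. Throughout, $M$ is a closed, connected, orientable manifold of dimension $n=2m+1$ with an integrable, strictly pseudoconvex CR structure $(H(M),J)$. Except in Example~\ref{torus}, we assume $m\geq 2$.

An adapted {\em pseudo-Hermitian form} $\theta$ has kernel $H(M)$, and $g_\theta=\frac12{\rm d}\theta(\cdot,J\cdot)$ is positive definite on $H(M)$. Let $T$ be its Reeb field and $\operatorname{vol}_\theta=\theta\wedge({\rm d}\theta)^m$. The {\em Webster--Tanaka connection} $\nabla$ preserves $H(M)$, $T$, $J$ and $g_\theta$. Its torsion is
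\[
\operatorname{Tor}(X,Y)={\rm d}\theta(X,Y)T,\qquad \operatorname{Tor}(T,X)=\tau X,\qquad X,Y\in H(M),
\]
where $\tau$ is a symmetric, trace-free endomorphism of $H(M)$. The divergence of a vector field $X$ with respect to $\operatorname{vol}_\theta$ is $\operatorname{tr}\nabla X$. On any vector bundle with connection and curvature $R$, the operators $\nabla^2_{X,Y}=\nabla_X\nabla_Y-\nabla_{\nabla_XY}$ satisfy
\begin{equation}\label{ricci}
\nabla^2_{X,Y}-\nabla^2_{Y,X}=R(X,Y)-\nabla_{\operatorname{Tor}(X,Y)}.
\end{equation}

Write $H(M)\otimes\CC=T_{10}\oplus T_{01}$. For a local orthonormal frame $e_1,Je_1,\dots,e_m,Je_m$ put $Z_a=(e_a-\ii Je_a)/\sqrt2$. Then $g_\theta(Z_a,\bar Z_b)=\delta_{ab}$ and ${\rm d}\theta(Z_a,\bar Z_b)=2\ii\delta_{ab}$. The curvature components $R_{a\bar bc\bar d}=g_\theta(R(Z_a,\bar Z_b)Z_c,\bar Z_d)$ are symmetric in $a,c$ and in $b,d$. The Ricci tensor and the {\em Webster scalar curvature} are
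\[
r_{a\bar b}=\sum_cR_{a\bar bc\bar c},\qquad \scalW=2\sum_ar_{a\bar a}.
\]
The {\em canonical bundle} $\cK=\Lambda^{m+1,0}(M)$ is identified with $\Lambda^mT_{10}^*$ by contraction with $T$. Its curvature is $-r_{a\bar b}$ on $(Z_a,\bar Z_b)$ and vanishes on $T_{01}\times T_{01}$. The derivative on $\cK$ along $T_{01}$ does not depend on $\theta$.

The {\em CR Yamabe constant} is
\[
\cY=\inf_\theta\frac{\int_M\scalW\operatorname{vol}_\theta}{\big(\int_M\operatorname{vol}_\theta\big)^{m/(m+1)}}.
\]
We have $\cY>0$ if and only if some $\theta$ has $\scalW>0$. This is already the case if some $\theta$ has $\scalW\geq0$ and $\scalW\not\equiv0$. If some $\theta$ has $\scalW\equiv0$, then $\cY=0$ (see \cite{JL}).

\section{Spinors and the Kohn--Dirac operator}\label{Sec3}

Let $\hat M\to M$ be a connected covering, possibly trivial or infinite. We lift all structures to $\hat M$.

\begin{Definition}
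A complex line bundle $E\to\hat M$ has {\em exponent} $t\in\mathbb{Q}$ if it is equipped with an isomorphism $E^u\cong\cK^v$ for integers $u>0$ and $v$ with $t=v/u$.
\end{Definition}

Such a bundle inherits a Hermitian metric and a connection, whose curvature is $t$ times that of $\cK$. It is a CR line bundle, and its Cauchy--Riemann operator is independent of $\theta$. Let also $F\to\hat M$ be a flat unitary bundle, whose fiber may be a Hilbert space of any dimension. We put
\[
\Sigma=\bigoplus_{j=0}^m\Sigma_j,\qquad \Sigma_j=\Lambda^jT_{01}^*\otimes E\otimes F,
\]
and write $\phi=\sum\phi_j$ accordingly. Sections are smooth with compact support, and $(\cdot,\cdot)$, $\|\cdot\|$ refer to the $L_2$-inner product for $\operatorname{vol}_\theta$. The degrees $j=0$ and $j=m$ are called {\em extremal}.

Let $w_a$ be exterior multiplication by $\bar Z_a^*$, and let $\iota_a=w_a^*$ be contraction with $\bar Z_a$. Then $w_a\iota_b+\iota_bw_a=\delta_{ab}$, and $\sum w_a\iota_a=j$ on $\Sigma_j$. The {\em Kohn--Dirac operator} is
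\[
D_\theta=D_++D_-,\qquad D_+=\sqrt2\sum_aw_a\nabla_{\bar Z_a},\qquad D_-=-\sqrt2\sum_a\iota_a\nabla_{Z_a}.
\]
Here $D_+/\sqrt2$ is the differential of the Kohn--Rossi complex twisted by $E\otimes F$, and $D_-$ is the formal adjoint of $D_+$. Hence $D_\pm^2=0$, and $\frac12D_\theta^2$ is the Kohn Laplacian. Since the images of $D_+$ and $D_-$ are orthogonal,
\begin{equation}\label{orth}
\|D_\theta\phi\|^2=\|(D_+-D_-)\phi\|^2=\sum_j\|D_\theta\phi_j\|^2.
\end{equation}

Suppose that $\hat M=M$, that $F$ has finite rank, and that $0<q<m$. By Kohn's theory \cite{FK,Tan}, the space $\cH^q$ of sections of $\Sigma_q$ with $D_\theta\phi=0$ is finite dimensional and isomorphic to the Kohn--Rossi group $H^q(M,E\otimes F)$. Moreover, there is $\kappa>0$ with
\begin{equation}\label{kohn}
\|D_\theta\phi\|^2\geq\kappa\|\phi\|^2\qquad\text{for all }\phi\in\Gamma(\Sigma_q),\ \phi\perp\cH^q.
\end{equation}

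Spin structures on $M$ correspond to square roots $\sqrt{\cK}$. For $E=\sqrt{\cK}$ and trivial $F$, the bundle $\Sigma$ is the complex spinor bundle, and its connection is the lift of the Webster--Tanaka connection (see \cite{Hitch}, \cite[Section~10]{Lei}).

\section{Vanishing theorems for twisted Kohn--Rossi cohomology}\label{Sec4}

We write $\nabla_{10}$ and $\nabla_{01}$ for the covariant derivatives along $T_{10}$ and $T_{01}$, and put
\[
\cN=-\ii\nabla_T,\qquad \Delta_{10}=\nabla_{10}^*\nabla_{10},\qquad \Delta_{01}=\nabla_{01}^*\nabla_{01},\qquad r_*=\sum_{a,b}r_{a\bar b}\,w_b\iota_a.
\]
The operator $\cN$ is formally self-adjoint and preserves degrees. The next formulas are those of Tanaka \cite{Tan} (cf.\ \cite{Lei,Pet}). We include the derivation because signs matter later.

\begin{Proposition}\label{SL}
Let $E$ have exponent $t$. On sections of $\Sigma_j$ we have
\begin{align}
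2m\,\cN&=\Delta_{10}-\Delta_{01}-r_*+\frac t2\,\scalW,\label{Nformula}\\
\frac12D_\theta^2&=\frac jm\Delta_{10}+\frac{m-j}{m}\Delta_{01}+\Big(\frac{m-j}{m}-t\Big)r_*+\frac{tj}{2m}\,\scalW.\label{SLformula}
\end{align}
\end{Proposition}

\begin{proof}
Abbreviate $\nabla^2_{a\bar b}=\nabla^2_{Z_a,\bar Z_b}$, and so on. Then $\Delta_{01}=-\sum\nabla^2_{a\bar a}$ and $\Delta_{10}=-\sum\nabla^2_{\bar aa}$. By \eqref{ricci},
\begin{equation}\label{comm}
\nabla^2_{a\bar b}-\nabla^2_{\bar ba}=R^\Sigma_{a\bar b}+2\delta_{ab}\cN,\qquad
R^\Sigma_{a\bar b}=\sum_{c,d}R_{a\bar bc\bar d}\,w_d\iota_c-t\,r_{a\bar b}.
\end{equation}
The curvature symmetries give $\sum R^\Sigma_{a\bar a}=r_*-\frac t2\scalW$, so the trace of \eqref{comm} is \eqref{Nformula}. Next, $w_b\iota_aw_d\iota_c=\delta_{ad}w_b\iota_c-w_bw_d\iota_a\iota_c$, and the last term is skew in $a,c$. Hence $\sum w_b\iota_aR^\Sigma_{a\bar b}=(1-t)r_*$. Therefore
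\begin{align*}
\frac12D_\theta^2&=-\sum_{a,b}\big(w_b\iota_a\nabla^2_{\bar ba}+\iota_aw_b\nabla^2_{a\bar b}\big)
=\Delta_{01}+\sum_{a,b}w_b\iota_a\big(\nabla^2_{a\bar b}-\nabla^2_{\bar ba}\big)\\
&=\Delta_{01}+(1-t)r_*+2j\,\cN.
\end{align*}
Inserting \eqref{Nformula} gives \eqref{SLformula}.
\end{proof}

\begin{Theorem}\label{vanishing}
Let $0<q<m$, and let $E\to\hat M$ have exponent $\frac{m-q}{m}$.
\begin{enumerate}\itemsep=0pt
\item[$1.$] For every flat unitary bundle $F$ and every $\phi\in\Gamma_c(\Sigma_q)$,
\[
\|D_\theta\phi\|^2\geq\frac{q(m-q)}{m^2}\,\min_M\scalW\cdot\|\phi\|^2.
\]
\item[$2.$] If $\cY>0$, $\hat M=M$ and $F$ has finite rank, then $H^q(M,E\otimes F)=\{0\}$.
\end{enumerate}
\end{Theorem}

\begin{proof}
For $j=q$ the coefficient of $r_*$ in \eqref{SLformula} vanishes, which gives part~1. For part~2 choose $\theta$ with $\scalW>0$. Then $\cH^q=\{0\}$, and the Kohn--Rossi group does not depend on $\theta$.
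\end{proof}

\begin{Remark}
A ${\rm spin}^\CC$ structure of weight $\ell\in\ZZ$ in the sense of \cite{Lei} has exponent $t=\frac{m+2-\ell}{2(m+2)}$. This equals $\frac{m-q}{m}$ for some integer $\ell$ only if $m$ divides $4q$. So \cite[Corollary~10.4]{Lei} is the case $\frac qm\in\{\frac14,\frac12,\frac34\}$ of part~2, and says nothing for odd $m$. The extension is a direct consequence of Tanaka's formula, and we need it for Theorem~\ref{aspherical}. By Example~\ref{sharp} the exponent is optimal.
\end{Remark}

\section{An elliptic deformation of the Kohn--Dirac operator}\label{Sec5}

Fix a degree $0<q<m$. Let $\gamma$ and $\nu$ be the parallel endomorphisms of $\Sigma$ given by
\[
\gamma=(-1)^j,\qquad \nu=q-j\qquad\text{on }\Sigma_j.
\]
For $\eps,\delta>0$ we define the formally self-adjoint operator
\begin{equation}\label{P}
P=P_{\eps,\delta}:=D_\theta+\eps\,\gamma\cN+\delta\,\gamma\nu.
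\end{equation}

Consider the Riemannian metric $g_\eps=g_\theta+\eps^{-2}\theta^2$ with the orthonormal frame $s_0=\eps T$, $s_{2a-1}=e_a$, $s_{2a}=Je_a$. The rules
\[
s_0\cdot=-\ii\gamma,\qquad e_a\cdot=w_a-\iota_a,\qquad Je_a\cdot=\ii(w_a+\iota_a)
\]
define a parallel Clifford multiplication, for which $\Lambda^*T_{01}^*\otimes E$ is irreducible. It is thus the spinor bundle of a ${\rm spin}^\CC$ structure on $(\hat M,g_\eps)$. Let $D^{g_\eps}$ be the Riemannian Dirac operator of this structure, twisted by $F$.

\begin{Lemma}\label{dirac}
\begin{enumerate}\itemsep=0pt
\item[$(a)$] We have $P=\sum_{i=0}^{2m}s_i\cdot\nabla_{s_i}+\delta\gamma\nu$. The difference $P-D^{g_\eps}$ is a bounded, self-adjoint bundle endomorphism.
\item[$(b)$] If $q=\frac m2$, then $\gamma\nu$ is Clifford multiplication by the real $3$-vector $-\frac12\,s_0\sum_ae_a\,Je_a$.
\end{enumerate}
\end{Lemma}

\begin{proof}
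(a) We have $s_0\cdot\nabla_{s_0}=\eps\gamma\cN$ and
\[
e_a\cdot\nabla_{e_a}+Je_a\cdot\nabla_{Je_a}=\sqrt2\,\big(w_a\nabla_{\bar Z_a}-\iota_a\nabla_{Z_a}\big).
\]
This gives the formula. The connection $\nabla$ preserves $g_\eps$, so it differs from the Levi-Civita connection by a $1$-form on the compact manifold $M$ with values in skew endomorphisms. Hence $P-D^{g_\eps}$ has order zero and is bounded. Both operators are formally self-adjoint, because the volume form of $g_\eps$ is a constant multiple of $\operatorname{vol}_\theta$.

(b) We have $e_a\cdot Je_a\cdot=\ii(2w_a\iota_a-1)$. The sum over $a$ is $\ii(2j-m)=-2\ii\nu$ on $\Sigma_j$. Multiplying by $s_0\cdot=-\ii\gamma$ gives $-2\gamma\nu$.
\end{proof}

Two terms in $P^2$ involve $\cN$ linearly. We compare them with
\[
Q(\phi):=\|D_\theta\phi\|^2+\|\phi\|^2=\sum_jQ(\phi_j).
\]
The difficulty is that $Q$ controls only half of the derivatives along $H(M)$ in the extremal degrees.

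\begin{Lemma}\label{errors}
There is a constant $C>0$, depending only on $(M,J,\theta)$ and the exponent of $E$, such that all $\phi\in\Gamma_c(\Sigma)$ satisfy
\begin{enumerate}\itemsep=0pt
\item[$(a)$] $(\nu\cN\phi,\phi)\geq-C\,Q(\phi)$,
\item[$(b)$] $|(\gamma[\cN,D_\theta]\phi,\phi)|\leq C\,Q(\phi)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We let $C$ change from line to line. Since $M$ is compact and $F$ is flat, the torsion and the curvature of $\Sigma$ are bounded independently of $\hat M$ and $F$. By \eqref{SLformula},
\begin{equation}\label{sub}
j\,\|\nabla_{10}\phi_j\|^2+(m-j)\|\nabla_{01}\phi_j\|^2\leq C\,Q(\phi_j).
\end{equation}

(a) From \eqref{Nformula} and \eqref{sub} we get
\[
(\cN\phi_j,\phi_j)\geq-C\,Q(\phi_j)\quad\text{for }j<m,\qquad
(\cN\phi_j,\phi_j)\leq C\,Q(\phi_j)\quad\text{for }j>0.
\]
Where $\nu>0$ we have $j<q<m$ and use the first inequality. Where $\nu<0$ we have $j>q>0$ and use the second. Summing over $j$ proves (a).

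(b) As $T$ is parallel, \eqref{ricci} gives
\begin{align*}
[\nabla_T,D_+]&=\sqrt2\sum_aw_a\big(R^\Sigma(T,\bar Z_a)-\nabla_{\tau\bar Z_a}\big),\\
[\nabla_T,D_-]&=-\sqrt2\sum_a\iota_a\big(R^\Sigma(T,Z_a)-\nabla_{\tau Z_a}\big).
\end{align*}
So $A:=[\cN,D_+]$ and its formal adjoint $A^*=-[\cN,D_-]$ differentiate along $H(M)$ only, with bounded coefficients. By \eqref{sub},
\begin{equation}\label{Abound}
\|A\phi_j\|^2+\|A^*\phi_j\|^2\leq C\,Q(\phi_j)\qquad\text{for }0<j<m.
\end{equation}
Since $[\cN,D_\theta]=A-A^*$ and $A$ raises the degree by one,
\[
|(\gamma[\cN,D_\theta]\phi,\phi)|\leq2\sum_{j=0}^{m-1}|(A\phi_j,\phi_{j+1})|.
\]
For $j\geq1$ we apply \eqref{Abound} to $\phi_j$. For $j=0$ we write $(A\phi_0,\phi_1)=(\phi_0,A^*\phi_1)$ and apply \eqref{Abound} to $\phi_1$. This is allowed because $m\geq2$. The Cauchy--Schwarz inequality now gives (b).
\end{proof}

\begin{Theorem}\label{main}
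Let $0<q<m$ and $\kappa>0$. Put $\delta=\min\{1,\frac12\sqrt\kappa\}$ and let $0<\eps\leq\frac{\delta^2}{12C}$, with $C$ as in Lemma~$\ref{errors}$. Then every $\phi\in\Gamma_c(\Sigma)$ whose component of degree $q$ satisfies $\|D_\theta\phi_q\|^2\geq\kappa\|\phi_q\|^2$ obeys
\[
\|P_{\eps,\delta}\,\phi\|\geq\frac\delta2\,\|\phi\|.
\]
\end{Theorem}

\begin{proof}
Put $P_0=D_\theta+\delta\gamma\nu$. The operator $\gamma$ anticommutes with $D_\theta$, and $[\nu,D_\theta]=D_--D_+$. Hence
\[
P_0^2=D_\theta^2+\delta^2\nu^2+\delta\gamma(D_--D_+).
\]
We have $\nu^2\geq1$ in all degrees other than $q$. With \eqref{orth} we obtain
\begin{align*}
\|P_0\phi\|^2&\geq\|D_\theta\phi\|^2+\delta^2\big(\|\phi\|^2-\|\phi_q\|^2\big)-\delta\|D_\theta\phi\|\,\|\phi\|\\
&\geq\frac12\|D_\theta\phi\|^2+\frac{\delta^2}{2}\|\phi\|^2-\delta^2\|\phi_q\|^2.
\end{align*}
By assumption and \eqref{orth}, $\delta^2\|\phi_q\|^2\leq\frac14\|D_\theta\phi_q\|^2\leq\frac14\|D_\theta\phi\|^2$. Thus
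\begin{equation}\label{P0}
\|P_0\phi\|^2\geq\frac14\|D_\theta\phi\|^2+\frac{\delta^2}{2}\|\phi\|^2.
\end{equation}
Since $\cN$ commutes with $\gamma$ and $\nu$,
\[
P^2=P_0^2+\eps^2\cN^2+\eps\,\gamma[\cN,D_\theta]+2\eps\delta\,\nu\cN.
\]
We drop the non-negative term $\eps^2\cN^2$ and use Lemma~\ref{errors} with $\delta\leq1$:
\[
\|P\phi\|^2\geq\|P_0\phi\|^2-3C\eps\,Q(\phi)\geq\|P_0\phi\|^2-\frac14\|D_\theta\phi\|^2-\frac{\delta^2}{4}\|\phi\|^2.
\]
By \eqref{P0} the right hand side is at least $\frac{\delta^2}{4}\|\phi\|^2$.
\end{proof}

Theorems~\ref{vanishing} and~\ref{main} combine as follows.

\begin{Corollary}\label{invertible}
Let $\scalW>0$ and $0<q<m$. There are $\eps,\delta>0$ such that
\[
\|P_{\eps,\delta}\,\phi\|\geq\frac\delta2\,\|\phi\|\qquad\text{for all }\phi\in\Gamma_c(\Sigma),
\]
for every covering $\hat M$, every $E\to\hat M$ of exponent $\frac{m-q}{m}$ and every flat unitary bundle $F$.
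\end{Corollary}

\section{Harmonic spinors and the $\alpha$-invariant}\label{Sec6}

A closed spin manifold of dimension $n$ has an invariant $\alpha(M)\in KO_n({\rm pt})$, which depends only on its spin bordism class. For odd $n$ this group is trivial unless $n\equiv1\operatorname{mod}8$, where it is $\ZZ_2$. In that case we use two facts.
\begin{itemize}\itemsep=0pt
\item For any Riemannian metric, $\alpha(M)$ is the complex dimension modulo $2$ of the kernel of the Dirac operator (see \cite{Hitch}, \cite[Chapter~II, \S~7]{LM}).
\item The complex spinor module has a ${\rm Spin}(n)$-equivariant antilinear involution $\sigma$, which anticommutes with Clifford multiplication by real vectors (see \cite[Section~1.7]{Fri}).
\end{itemize}

\begin{Theorem}\label{parity}
Let $M^{2m+1}$ be a closed spin manifold with $m\equiv0\operatorname{mod}4$. For every strictly pseudoconvex CR structure on $M$, with $\sqrt{\cK}$ determined by the spin structure,
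\[
\dim H^{\frac m2}\big(M,\sqrt{\cK}\big)\equiv\alpha(M)\quad\operatorname{mod}2.
\]
If $\alpha(M)\neq0$, every such CR structure has $H^{\frac m2}\big(M,\sqrt{\cK}\big)\neq\{0\}$ and $\cY\leq0$.
\end{Theorem}

\begin{proof}
Take any $\theta$, and let $\hat M=M$, $E=\sqrt{\cK}$, $q=\frac m2$ and $F$ the trivial line bundle. Put $h=\dim\cH^q$. Let $\kappa$ be as in \eqref{kohn}, and $\delta$, $\eps$ as in Theorem~\ref{main}. Then
\[
\|P\phi\|\geq\frac\delta2\|\phi\|\qquad\text{for all }\phi\in\Gamma(\Sigma),\ \phi\perp\cH^q.
\]
For $\phi\in\cH^q$ we have $D_\theta\phi=0$ and $\nu\phi=0$, so $P\phi=\eps\gamma\cN\phi$. As $\cH^q$ is a finite dimensional space of smooth sections, after decreasing $\eps$ we have
\[
\|P\phi\|\leq\frac\delta4\|\phi\|\qquad\text{for all }\phi\in\cH^q.
\]
The operator $P$ is elliptic and self-adjoint. By the min-max principle for $P^2$, it has exactly $h$ eigenvalues in $(-\frac\delta2,\frac\delta2)$, counted with multiplicity.

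The involution $\sigma$ acts on $\Sigma$. It commutes with the lift of any metric connection, and it anticommutes with real Clifford elements of odd degree. By Lemma~\ref{dirac} it anticommutes with all the self-adjoint elliptic operators
\[
P^{(u)}=(1-u)D^{g_\eps}+uP,\qquad 0\leq u\leq1.
\]
So their spectra are symmetric about zero, including multiplicities. For any $c>0$ the number of eigenvalues of $P^{(u)}$ in $(-c,c)$ is therefore congruent to $\dim\ker P^{(u)}$ modulo $2$. This number is locally constant in $u$ when $\pm c$ are not eigenvalues. Hence the parity of $\dim\ker P^{(u)}$ is independent of $u$, and
\[
h\equiv\dim\ker P\equiv\dim\ker D^{g_\eps}\equiv\alpha(M)\quad\operatorname{mod}2.
\]
The last assertion follows from Theorem~\ref{vanishing}.
\end{proof}

\begin{Corollary}\label{simply}
A closed, simply connected, strictly pseudoconvex CR manifold of dimension at least $5$ with $\cY>0$ admits a Riemannian metric of positive scalar curvature.
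\end{Corollary}

\begin{proof}
A closed, simply connected manifold of dimension at least $5$ has such a metric if it is not spin \cite{GL2}, or if it is spin with $\alpha(M)=0$ \cite{Sto}. In the spin case $\alpha(M)=0$ by Theorem~\ref{parity} if $4$ divides $m$, and for dimensional reasons otherwise.
\end{proof}

\section{Obstructions involving the fundamental group}\label{Sec7}

\subsection{The Rosenberg index}

Let $M^n$ be spin with fundamental group $\pi$ and universal covering $\tilde M$. Let $C^*\pi$ be the maximal real group $C^*$-algebra, and let $\mathcal{L}=\tilde M\times_\pi C^*\pi$ be the flat Mishchenko bundle. Let $\mathfrak{S}$ be the real spinor bundle with fiber ${\rm Cl}_n$. The {\em Rosenberg index}
\[
\alpha_\pi(M)\in KO_n(C^*\pi)
\]
is the index of the ${\rm Cl}_n$-linear Dirac operator on $\mathfrak{S}\otimes\mathcal{L}$, for any metric. It can be computed from any odd, formally self-adjoint, ${\rm Cl}_n$- and $C^*\pi$-linear operator with the same principal symbol. The closure of such an operator is regular and self-adjoint, and the index is zero if it is invertible (see \cite{Ros,Sto2}).

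\begin{Theorem}\label{Rosenberg}
Let $M^{2m+1}$ be a closed spin manifold with $m\geq2$ even. If $M$ admits a strictly pseudoconvex CR structure with $\cY>0$, then $\alpha_\pi(M)=0$. In particular, $M$ is not enlargeable.
\end{Theorem}

\begin{proof}
Choose $\theta$ with $\scalW>0$. Take $\hat M=M$, $E=\sqrt{\cK}$, $q=\frac m2$, and $\eps,\delta$ from Corollary~\ref{invertible}. For the metric $g_\eps$ we define on $\mathfrak{S}\otimes\mathcal{L}$
\[
\mathfrak{P}=\sum_{i=0}^{2m}s_i\cdot\nabla_{s_i}-\frac\delta2\sum_{a=1}^ms_0\cdot e_a\cdot Je_a\cdot{},
\]
where $\nabla$ is the lift of the Webster--Tanaka connection. This operator is odd, formally self-adjoint, ${\rm Cl}_n$- and $C^*\pi$-linear, and it has the symbol of the Dirac operator. So its index is $\alpha_\pi(M)$.

Represent the complexification of $C^*\pi$ faithfully on a Hilbert space $V$, and let $F=\tilde M\times_\pi V$. For a smooth section $\psi$ of $\mathfrak{S}\otimes\mathcal{L}$ and $v\in V$ we obtain a section $\psi v$ of $\mathfrak{S}_\CC\otimes F$. It satisfies
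\[
\|\psi v\|^2=\langle v,(\psi,\psi)_{C^*\pi}\,v\rangle,\qquad \mathfrak{P}(\psi v)=(\mathfrak{P}\psi)v.
\]
As a left module, ${\rm Cl}_n\otimes\CC$ is an orthogonal sum of irreducible modules. Since $n$ is odd, there are two types, which differ by the sign of Clifford multiplication by vectors. Both terms of $\mathfrak{P}$ have odd Clifford degree. By Lemma~\ref{dirac}, on $\mathfrak{S}_\CC\otimes F$ the operator $\mathfrak{P}$ is thus an orthogonal sum of copies of $\pm P$.

Corollary~\ref{invertible} gives $\|(\mathfrak{P}\psi)v\|\geq\frac\delta2\|\psi v\|$ for all $v$. By faithfulness,
\[
(\mathfrak{P}\psi,\mathfrak{P}\psi)_{C^*\pi}\geq\frac{\delta^2}{4}\,(\psi,\psi)_{C^*\pi}.
\]
Hence $\mathfrak{P}$ is invertible and $\alpha_\pi(M)=0$. Closed enlargeable spin manifolds have $\alpha_\pi(M)\neq0$ by \cite{HS1,HS2}.
\end{proof}

\subsection{Aspherical manifolds}

For general $m$ we work on a covering where $\cK$ has a suitable root. The deck group need not act on this root, so we use the {\em coarse index}
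\[
\operatorname{Ind}\colon\ K_1(X)\to K_1(C^*X),
\]
which maps the locally finite $K$-homology of a complete Riemannian manifold $X$ to the $K$-theory of its Roe algebra. We need the following facts.
\begin{enumerate}\itemsep=0pt
\item[(i)] A Dirac operator plus a bounded, self-adjoint endomorphism is essentially self-adjoint and defines a class in $K_1(X)$, which depends only on the symbol. If the operator is invertible, the coarse index of this class vanishes. The map $\operatorname{Ind}$ is natural for continuous coarse maps (see \cite[Chapters~10--12]{HR}, \cite{Roe}).
\item[(ii)] The class of a ${\rm spin}^\CC$ Dirac operator in odd dimension restricts, on any open ball $U$, to the generator of $K_1(U)\cong\ZZ$ given by the orientation (see \cite[Chapter~11]{HR}).
\item[(iii)] If $X$ is the universal covering of a closed aspherical manifold whose fundamental group embeds coarsely into Hilbert space, then $\operatorname{Ind}$ is an isomorphism. This is Yu's theorem \cite{Yu}, together with the identification of $K$-homology and coarse $K$-homology for uniformly contractible spaces of bounded geometry \cite{HR2}.
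\end{enumerate}
The groups in (iii) include all amenable groups and all groups of finite asymptotic dimension (see \cite{NY}).

\begin{Theorem}\label{aspherical}
Let $B^{2m+1}$, $m\geq2$, be a closed, oriented, aspherical manifold whose fundamental group embeds coarsely into Hilbert space.
\begin{enumerate}\itemsep=0pt
\item[$1.$] Every strictly pseudoconvex CR structure on $B$ has $\cY\leq0$.
\item[$2.$] More generally, let $M^{2m+1}$ be closed and strictly pseudoconvex, and let $f\colon M\to B$ have non-zero degree. Let $\hat M$ be the covering belonging to the kernel of $f_*\colon\pi_1(M)\to\pi_1(B)$. If $c_1(\cK)$ is divisible in $H^2(\hat M,\ZZ)$ by some prime factor of $m$, then $\cY\leq0$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Part~1 is the case $f={\rm id}$ of part~2, since then $\hat M$ is contractible.

For part~2 we may assume that $f$ is smooth. The image of $f_*$ has finite index, so after replacing $B$ by a finite covering we may assume that $f_*$ is onto. Then $f$ lifts to an equivariant map $\hat f\colon\hat M\to\tilde B$ to the universal covering. This map is proper and coarse, and it has the same degree as $f$.

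Let $p$ be the prime factor in question. There is a line bundle $E\to\hat M$ with $E^p\cong\cK$. Its exponent is $\frac1p=\frac{m-q}{m}$ for the integer $q=m-\frac mp$, and $0<q<m$. Suppose $\cY>0$ and choose $\theta$ with $\scalW>0$. Let $P$ be the operator of Corollary~\ref{invertible}, with $F$ the trivial line bundle. By Lemma~\ref{dirac} and (i), $P$ is invertible and defines the class $[P]\in K_1(\hat M)$ of a ${\rm spin}^\CC$ Dirac operator. Hence
\[
\operatorname{Ind}\big(\hat f_*[P]\big)=\hat f_*\operatorname{Ind}[P]=0,
\]
and (iii) gives $\hat f_*[P]=0$.

Now let $U\subset\tilde B$ be a small ball around a regular value of $\hat f$. Its preimage consists of finitely many balls, each mapped diffeomorphically onto $U$. By (ii), the restriction of $\hat f_*[P]$ to $K_1(U)\cong\ZZ$ is $\pm\deg f\neq0$. This is a contradiction.
\end{proof}

\section{Examples}\label{Sec8}

Several examples are circle bundles. Let $N$ be a projective manifold of complex dimension $m$, let $L$ be an ample line bundle, and fix a K\"ahler form in $c_1(L)$. The unit circle bundle $M$ of $L^{-1}$ is strictly pseudoconvex. It has a pseudo-Hermitian form with $\tau=0$ whose Webster scalar curvature is a positive constant times the lift of the scalar curvature of $N$. The bundle $\cK$ is the pullback of the canonical bundle of $N$, and the pullback of $L$ is trivial as a CR line bundle. For a holomorphic line bundle $E'\to N$ with pullback $E$, Fourier decomposition along the fibers gives
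\begin{equation}\label{fourier}
H^q(M,E)\cong\bigoplus_{k\in\ZZ}H^q\big(N,E'\otimes L^k\big),\qquad 0<q<m
\end{equation}
(see \cite{Tan}, \cite[Sections~11 and~12]{Lei}).

\begin{Example}\label{hyper}
Let $4$ divide $m$, and let $N$ be the Hilbert scheme of $\frac m2$ points on a projective K3 surface. Then $N$ is simply connected, its canonical bundle is trivial, and $H^j(N,\mathcal{O})\cong\CC$ for even $j\leq m$ (see \cite{Bea}). Choose $L$ ample with $c_1(L)$ primitive. Then $M$ is simply connected and $\sqrt{\cK}$ is trivial. By Kodaira vanishing and Serre duality only $k=0$ contributes to \eqref{fourier}, so
\[
H^{\frac m2}\big(M,\sqrt{\cK}\big)\cong H^{\frac m2}(N,\mathcal{O})\cong\CC.
\]
In \cite[Section~12]{Lei} this non-vanishing is used to exclude $\scalW>0$ for the natural CR structure. Theorem~\ref{parity} gives $\alpha(M)\neq0$. Therefore {\em every} strictly pseudoconvex CR structure on $M$, with any contact distribution, has $H^{\frac m2}\big(M,\sqrt{\cK}\big)\neq\{0\}$ and $\cY\leq0$. The value $\cY=0$ is attained over the Ricci-flat metric of \cite{Yau}. This gives simply connected examples in the dimensions $9,17,25,\dots$.
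\end{Example}

\begin{Example}\label{nil}
Let $M$ be the quotient of the Heisenberg group of dimension $2m+1\geq5$ by a lattice. It is aspherical with nilpotent fundamental group. By Theorem~\ref{aspherical} every strictly pseudoconvex CR structure on $M$ has $\cY\leq0$, and the flat structure has $\cY=0$. In particular, Dietrich's invariant \cite{Die}, the supremum of $\cY$ over the CR structures on a fixed contact manifold, is zero for the standard contact structures here and in Example~\ref{hyper}.

If $m$ is even, part~2 of Theorem~\ref{aspherical} also excludes $\cY>0$ on the connected sum of $M$ with any closed spin manifold. Part~1 applies as well to the circle bundles over compact quotients of the ball in $\CC^m$. These are aspherical, and their fundamental groups, being extensions of hyperbolic groups by $\ZZ$, have finite asymptotic dimension.
\end{Example}

\begin{Example}\label{torus}
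The assumption $m\geq2$ is necessary. On the $3$-torus with coordinates $(x,y,z)$ modulo $2\pi$ let
\[
\theta=\cos z\,{\rm d}x+\sin z\,{\rm d}y,\qquad X=\partial_z,\qquad Y=JX=-\sin z\,\partial_x+\cos z\,\partial_y.
\]
Then $[X,Y]=-T$, $[X,T]=Y$, $[Y,T]=0$ and $g_\theta(X,X)=\frac12$. The fields $X$, $Y$ are parallel along $H(M)$, and $\nabla_TY=\frac12X$. Hence $R(X,Y)Y=\frac12X$ and $\scalW=2$, although the torus is spin, enlargeable and aspherical.
\end{Example}

\begin{Example}\label{sharp}
Let $0<q<m$, and let $t\in(0,1)$ be rational with $t\neq\frac{m-q}{m}$. We construct $M$ with $\scalW>0$ and a line bundle $E$ of exponent $t$ with $H^q(M,E)\neq\{0\}$.

Let $N=\CC P^a\times S^b$, where $a,b\geq1$, $a+b=m$, and $S$ is a closed Riemann surface of genus at least $2$. Let $K_+$ and $K_-$ be the pullbacks of the canonical bundles of $\CC P^a$ and $S^b$. For positive integers $u,v$ put $L=K_+^{-u}\otimes K_-^{v}$. The product of K\"ahler--Einstein metrics in $c_1(L)$ has, up to a positive factor, the Ricci eigenvalues $\frac1u$ and $-\frac1v$ with multiplicities $a$ and $b$. So $\scalW>0$ exactly when $av>bu$.

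On $M$ we have $K_+^u\cong K_-^v$ as CR line bundles, hence $K_+^{u+v}\cong\cK^v$ and $K_-^{u+v}\cong\cK^u$. By \eqref{fourier} and the K\"unneth formula, $H^a(M,K_+)$ and $H^b(M,K_-)$ are non-zero. If $t>\frac{m-q}{m}$, take $a=q$, $\frac{v}{u+v}=t$ and $E=K_+$. If $t<\frac{m-q}{m}$, take $b=q$, $\frac{u}{u+v}=t$ and $E=K_-$. In both cases the inequality for $t$ is equivalent to $av>bu$.
\end{Example}

\end{document}
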